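\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qo}{\mathbb{Q}_{\mathrm{odd}}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\til}{\widetilde}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\Hab}{\widehat{\Z[q]}}

\allowdisplaybreaks

\title[Wilson lines determine the 3-manifold]{Chern-Simons theory with Wilson lines is a complete invariant of closed 3-manifolds}
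\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a handlebody embedded in a closed oriented 3-manifold $M$, $SU(2)$ Chern-Simons theory assigns the amplitudes of all Wilson lines running inside it. We prove that the set of functionals obtained in this way, each taken up to scale, determines $M$ up to orientation-preserving diffeomorphism. For integral homology spheres, the perturbative expansions of the amplitudes at the trivial connection already determine $M$.

The proof shows that the functional of one half of a Heegaard splitting is rigid: it determines the ambient manifold and the embedding up to a connected summand. The tools are taut ideal triangulations and a modular transformation formula for state sums at roots of unity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Chern-Simons theory produces invariants of 3-manifolds, both non-perturbatively \cite{Wit89}, \cite{RT91} and by expansion around flat connections \cite{AS94}, \cite{MW25}. A basic question is how much of the manifold the theory remembers. The partition function does not remember everything: there are distinct closed 3-manifolds with the same $SU(2)$ invariants at all levels \cite{Lic93}, and even with the same invariants for all modular categories \cite{Fun13}. In this work we show that nothing is lost once the Wilson lines are taken into account. The gauge group $SU(2)$ is enough, and one does not need to know where in the manifold the lines run.

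All 3-manifolds below are smooth, compact, connected and oriented. The sign $\cong$ stands for an orientation-preserving diffeomorphism.

\subsection{Wilson functionals}

\subsubsection{Path integral heuristics}
Let $M$ be closed and let $L\subset M$ be a framed link. Its amplitude at level $k$ is the path integral
\[
\int \mathcal{D}A\; e^{2\pi i k\, S_{CS}(A)}\prod_{K\subset L}\operatorname{tr}\operatorname{Hol}_K(A).
\]
Consider an observer who has access to a handlebody in $M$ and measures the amplitudes of all links inside it. The result is a table of numbers indexed by links in a \emph{model} handlebody, with no reference to $M$. We ask whether the set of all tables that can occur in $M$ determines $M$.

\subsubsection{Mathematical definition}
For odd $r\geq 3$, let $Z_r$ be the $SU(2)$ Reshetikhin-Turaev theory at level $r-2$, in the Kauffman bracket form of \cite{BHMV95}, with variable $A=e^{i\pi/2r}$. For each $g\geq 0$ fix a handlebody $H_g$ of genus $g$.

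\begin{defn}
The \emph{Wilson functional} of an orientation-preserving embedding $j\colon H_g\to M$ is the function
\[
W_j(r,L)=Z_r(M,j(L))
\]
of an odd integer $r\geq 3$ and a framed link $L\subset H_g$. Two functionals are \emph{proportional} if $W_{j'}(r,\cdot)=c_rW_j(r,\cdot)$ for some nonzero numbers $c_r$. We denote by $\WW(M)$ the set of proportionality classes of the $W_j$, for all $g$ and all $j$.
\end{defn}

Equivalently, $W_j$ lists the amplitudes of all spin networks on a spine of $j(H_g)$. Passing to proportionality classes discards the partition function and the framing anomaly, and keeps only the expectation values. We call $j$ a \emph{Heegaard embedding} if the closure of $M\setminus j(H_g)$ is a handlebody. Every closed $M$ admits one.

\subsection{Classification of closed 3-manifolds -- main result 1}

\begin{thm}\footnote{See Section \ref{ss: proof 1}.}\label{thm 1}
Let $M$ and $M'$ be closed 3-manifolds.
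\begin{enumerate}[(a)]
\item Let $j\colon H_g\to M$ be a Heegaard embedding and let $j'\colon H_g\to M'$ be any embedding with $W_{j'}$ proportional to $W_j$. Then there are a closed 3-manifold $N$ and a diffeomorphism $M'\cong M\# N$ carrying $j'$ to $j$. The connected sum is taken away from $j(H_g)$.
\item One has $\WW(M)\subset\WW(M')$ if and only if $M'\cong M\#N$ for some $N$ with $Z_r(N)\neq 0$ for all odd $r$.
\item One has
\[
\WW(M)=\WW(M')\quad\Longleftrightarrow\quad M\cong M'.
\]
\end{enumerate}
\end{thm}

There is no assumption on the homology or the geometry of the manifolds, nor on their moduli spaces of flat connections.

\subsection{The perturbative theory -- main result 2}
Let $M$ be an integral homology sphere. The amplitude of a framed link $L\subset M$ has a perturbative counterpart at the trivial connection, the Ohtsuki series
\[
Z^{\mathrm{pert}}(M,L)\in\Q[[q-1]],\qquad Z^{\mathrm{pert}}(S^3,\emptyset)=1,
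\]
see \cite{Oht96}, \cite{Hab08}, \cite{GL23}. We recall the definition that we use in Section \ref{ss: proof 2}. Let $\WW^{\mathrm{pert}}(M)$ be the set of functions $L\mapsto Z^{\mathrm{pert}}(M,j(L))$, for all $g$ and all orientation-preserving embeddings $j\colon H_g\to M$.

\begin{thm}\footnote{See Section \ref{ss: proof 2}.}\label{thm 2}
For integral homology spheres $M$ and $M'$, one has $\WW^{\mathrm{pert}}(M)=\WW^{\mathrm{pert}}(M')$ if and only if $M\cong M'$.
\end{thm}

\begin{rem}
We do not settle whether the partition function alone distinguishes $S^3$ from all other closed 3-manifolds. Theorem \ref{thm 1} (c) avoids this question, because the undetermined summand $N$ in (a) is removed by exchanging $M$ and $M'$. We also do not treat the variant of $\WW(M)$ in which handlebodies are replaced by disjoint unions of solid tori.
\end{rem}

\subsection{Outline of the proof}
The difficulty in Theorem \ref{thm 1} (a) is that nothing is known about the complement of $j'(H_g)$ except its vector in the TQFT. From this vector we have to produce embedded discs.
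\begin{enumerate}
\item We regard a state sum at $q=e^{2\pi i\tau}$ as a function $T$ of a rational number $\tau$, and prove a formula $T(\tau)=\sum_\alpha w_\alpha(\tau)T_\alpha(1/\tau)$ with continuous $w_\alpha$ (Proposition \ref{prop: transformation}).
\item We show that a nonzero $T$ cannot have such formulae in which the $w_\alpha$ decay at arbitrarily large exponential rates (Proposition \ref{prop: depth}).
\item Suppose that a boundary curve behaves in the TQFT as if it bounded a disc, and that the manifold carries a suitable angle structure. Then one and the same state sum does have such formulae (Proposition \ref{prop: obstruction}).
\item If the curve bounds no disc, the angle structure can be built from a taut ideal triangulation. Hence the disc exists (Proposition \ref{prop: disc}).
\end{enumerate}

\subsection{Motivating example: lens spaces}
The lens spaces $L(65,8)$ and $L(65,18)$ have the same $SU(2)$ partition functions \cite{Jef92}. Let $j$ be a genus one Heegaard embedding into the first. The boundary of the meridian disc of the other solid torus can be inserted next to any link at the cost of the factor $-A^2-A^{-2}$, so $W_j$ records its slope. This separates $W_j$ from the functionals of the Heegaard solid tori of $L(65,18)$. To separate the two sets $\WW$, however, one must also exclude all other knots in $L(65,18)$. Theorem \ref{thm 1} (a) does this.

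\subsection{Comparison to literature and historical remarks}
Mnev and Wernli \cite{MW25} construct invariants from the smooth irreducible components of the moduli space of flat connections, with a view to the asymptotics of $Z_r$. The present paper concerns the strength of the theory and does not use their construction. Asymptotic faithfulness \cite{And06}, \cite{FWW02} separates mapping classes, that is, cobordisms already known to be products. A recent preprint \cite{QHT} detects closed 3-manifolds by invariants of a different kind, coming from quantum higher Teichm\"uller theory.

The idea of comparing $\tau$ with $1/\tau$ is quantum modularity, due to Zagier \cite{Zag10}. Its matrix form and the word ``descendant'' come from Garoufalidis and Zagier \cite{GZ24}. Versions of the reciprocity law (\ref{reciprocity}) appear in \cite{GK15} and \cite{BD22}. Angle structures, including those with one edge of total angle zero, control the convergence of state integrals in the work of Andersen and Kashaev \cite{AK14}. The integrals implicit in Section \ref{sec: state sums} are close to those of Liu, Ming, Sun, Wu and Yang \cite{LMSWY}. The residue formula of Lemma \ref{lem: residue} is the usual Koszul-Dolbeault argument, cf.\ \cite[Chapter 5]{GH78}.

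Besides standard facts on TQFT and 3-manifolds, we use Lackenby's theorem on taut ideal triangulations \cite{Lac00}, which rests on Gabai's sutured hierarchies, the relative Turaev-Viro formula \cite{BGM07}, \cite{Yan23}, and the basic theory of $q$-holonomic modules \cite{Sab93}, \cite{GL16}. Theorem \ref{thm 2} also uses \cite{Hab04} and \cite{GL23}.

\section{Factorial sums and their modular transformation}\label{sec: sums}
In this section we study finite sums of products of quantum factorials. No topology is involved.

\subsection{Factorial sums}
Let $\Qo$ be the set of fractions $\tau=s/r$ with $s,r$ odd and coprime and $r>0$. It is dense in $\R$ and is preserved by $\tau\mapsto\tau+2$, $\tau\mapsto-\tau$ and $\tau\mapsto 1/\tau$. For $\tau=s/r\in\Qo$, $n\in\Z$ and $\varepsilon=\pm1$, put
\[
\{n\}_\tau=2\sin(\pi n\tau),\qquad
\psi^\varepsilon_\tau(n)=
\begin{cases}
(\{1\}_\tau\cdots\{n\}_\tau)^\varepsilon, & 0\leq n\leq r-1,\\
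0,&\text{otherwise}.
\end{cases}
\]
Define
\[
\beta^+_\tau(n)=\psi^+_\tau(n)-\{n\}_\tau\psi^+_\tau(n-1),\qquad
\beta^-_\tau(n)=\{n\}_\tau\psi^-_\tau(n)-\psi^-_\tau(n-1).
\]
These vanish unless $n\in\{0,r\}$. Hence, for all $n\in\Z$,
\begin{equation}\label{recursion}
\{n\}_\tau\,\beta^\varepsilon_\tau(n)=0.
\end{equation}

\begin{defn}
A \emph{datum} consists of signs $\varepsilon_1,\ldots,\varepsilon_f$ and linear forms $\ell_1,\ldots,\ell_f$ on $\R^n$ which have even integer coefficients and span the dual space. Its \emph{descendants} are the functions on $\Qo$ given by the finite sums
\begin{equation}\label{descendant}
T_{p,\mu}(\tau)=\sum_{c\in\Z^n}e^{i\pi\tau\mu(c)}\prod_{i=1}^f\psi_\tau^{\varepsilon_i}(\ell_i(c)+p_i).
\end{equation}
Here $p\in\Z^f$, and $\mu$ is a linear form with even integer coefficients. A \emph{factorial sum} is a finite linear combination, with coefficients in $\C[e^{\pm i\pi\tau}]$, of descendants of one or several data.
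\end{defn}

Since $\ell_i(c)$ is even, we have
\begin{equation}\label{symmetries}
T_{p,\mu}(\tau+2)=T_{p,\mu}(\tau),\qquad T_{p,\mu}(-\tau)=(-1)^{\sum p_i}\,T_{p,-\mu}(\tau).
\end{equation}

\begin{lem}\label{lem: finite}
Each datum has a finite list $V$ of descendants with the following property. Every descendant agrees, for all $\tau\in\Qo$ of sufficiently large denominator, with a linear combination of the members of $V$ whose coefficients are rational functions of $e^{i\pi\tau}$.
\end{lem}
The proof is in Appendix \ref{app: finite}.

\subsection{The double sine function}
For real $\tau>0$ we write $\eta=\frac14\min(1,\tau)$.

\begin{lem}\label{lem: G}
For $\tau>0$ there is a nowhere vanishing holomorphic function $G(x)=G_\tau(x)$ on the strip $-\tau<\re x<1$, jointly continuous in $(\tau,x)$, with the following properties. Here $C_0,\kappa>0$ are absolute constants.
\begin{enumerate}[(i)]
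\item $G(x+1)=-2\sin(\pi x/\tau)\,G(x)$ for $-\tau<\re x<0$.
\item If $\tau\in\Qo$, $n,m\in\Z$ and $-\tau<n\tau-m<1$, then
\begin{equation}\label{reciprocity}
\psi^\varepsilon_\tau(n)=(-1)^{nm}\,G(n\tau-m)^\varepsilon\,\psi^\varepsilon_{1/\tau}(m).
\end{equation}
\item For $-\tau+\eta\leq\re x\leq 1-\eta$,
\[
\left|\,\log|G(x)|-\pi\Big(\frac12+\frac{\re x-1/2}{\tau}\Big)|\im x|\,\right|\leq C_0(\tau+\tau^{-1}).
\]
\item If $\tau$ is large and $|\re x+\frac34\tau|\leq 2$, then $|G(x)|\leq e^{-\kappa\tau}$.
\end{enumerate}
\end{lem}
The proof is in Appendix \ref{app: G}.

\subsection{The transformation formula}
We consider identities of the form
\begin{equation}\label{transformation}
T(\tau)=\sum_\alpha w_\alpha(\tau)\,T_\alpha(1/\tau),\qquad \tau\in I\cap\Qo,
\end{equation}
where $I\subset(0,\infty)$ is an interval, the sum is finite, the $T_\alpha$ are descendants, and the $w_\alpha$ are continuous functions on all of $I$.

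\begin{prop}\label{prop: transformation}
Let $T=T_{p,\mu}$ be a descendant of a datum.
\begin{enumerate}[(a)]
\item For every $\tau_1>0$ there is an identity (\ref{transformation}) on $I=(0,\tau_1]$, with descendants $T_\alpha$ of the same datum and with $w_\alpha=O(e^{C/\tau})$ for some $C$.
\item Suppose there are a point $c^*\in\R^n$ and an integer $0\leq k\leq f$ such that:
\begin{itemize}
\item the numbers $\delta_i=-\ell_i(c^*)-p_i$ all lie in $[0,1]$;
\item the last $k$ factors have $\varepsilon_i=+1$ and $\delta_i=\frac34$;
\item for all $t\in\R^n$,
\begin{equation}\label{E}
E(t):=-\mu(t)+\sum_{i=1}^{f-k}\varepsilon_i\big(\tfrac12-\delta_i\big)|\ell_i(t)|\leq 0.
\end{equation}
\end{itemize}
Then there is an identity (\ref{transformation}) on $I=[1,\infty)$ with
\[
w_\alpha=O\big(e^{(C_0(f-k)+1-\kappa k)\tau}\big).
\]
\end{enumerate}
\end{prop}

For the proof we need a residue formula. Put $v_j=e^{2\pi iy_j/\tau}$ for $y\in\C^n$. Let $\theta_1,\ldots,\theta_n$ be odd variables, and let $\iota$ be the odd derivation with $\iota\theta_j=v_j-1$.

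\begin{lem}\label{lem: residue}
Let $\Omega=\Omega_0+\cdots+\theta_1\cdots\theta_n\,\Omega_{\mathrm{top}}$ be a polynomial in the $\theta_j$ whose coefficients in degree $d$ are smooth $(0,d)$-forms on $\C^n$. Assume that $(\bar\partial+\iota)\Omega=0$, that $\re y$ is bounded on the support of $\Omega$, and that $\Omega$ and $\bar\partial\Omega$ decay exponentially in $\im y$. Then, with a sign depending only on $n$,
\[
\sum_{y\in\tau\Z^n}\Omega_0(y)=\pm\,\tau^{-n}\int_{\C^n}\Omega_{\mathrm{top}}\wedge dy_1\wedge\cdots\wedge dy_n.
\]
\end{lem}
The proof is in Appendix \ref{app: residue}.

\begin{proof}[Proof of Proposition \ref{prop: transformation}]
Fix a smooth function $\phi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\tau\in\Qo$ be positive.

\textbf{Step 1.} (Interpolating one factorial.) Fix a sign $\varepsilon$, an integer $p$ and a number $\xi\in[-\tau+\eta,-2\eta]$. Put
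\[
\chi(u)=\phi\Big(\frac{u-\xi}{\eta}\Big)-\phi\Big(\frac{u-\xi-1}{\eta}\Big),\qquad
h(u)=\frac1\eta\,\phi'\Big(\frac{u-\xi}{\eta}\Big).
\]
The integer translates of $\chi$ sum to $1$. The support of $\chi$ lies in $[\xi,\xi+1+\eta]\subset[-\tau+\eta,1-\eta]$, and that of $h$ lies in $[-\tau+\eta,-\eta]$. In this step $\til\psi$, $\til\beta$ and $\{m\}$ stand for $\psi^\varepsilon_{1/\tau}$, $\beta^\varepsilon_{1/\tau}$ and $\{m\}_{1/\tau}$. For $y\in\C$ define
\begin{equation}\label{Psi}
\Psi(y)=\sum_{m\in\Z}(-1)^{pm}\chi(\re x)\,G(x)^\varepsilon\,\til\psi(m),\qquad x=y-m.
\end{equation}
This is a smooth function, and $\re y$ is bounded on its support. By (\ref{reciprocity}), $\Psi(n\tau)=\psi^\varepsilon_\tau(n)$ for all $n\equiv p\bmod 2$.

Put $\sigma=-2(-1)^p\sin(\pi x/\tau)$ and $\omega=(-1)^pe^{i\pi y/\tau}$. Since $\chi'(u)=h(u)-h(u-1)$, Lemma \ref{lem: G} (i) gives
\[
\frac{\partial\Psi}{\partial\bar y}=\frac12\sum_m(-1)^{pm}h(\re x)\,G(x)^\varepsilon\big(\til\psi(m)-\sigma^\varepsilon\til\psi(m-1)\big).
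\]
On the support of $h$ we have $|\sigma|\geq 2\sin(\pi\eta/\tau)$. By (\ref{recursion}), the last bracket equals $(\sigma-\{m\})B$, where
\[
B=\begin{cases}
\sigma^{-1}\til\beta(m)-\til\psi(m-1),&\varepsilon=+1,\\
\sigma^{-2}\til\beta(m)+\sigma^{-1}\til\psi(m),&\varepsilon=-1.
\end{cases}
\]
Moreover, $\sigma-\{m\}=i(\omega-1)\big(e^{-i\pi m/\tau}+(-1)^pe^{-i\pi x/\tau}\big)$. Therefore $\partial\Psi/\partial\bar y=(\omega-1)\,\Xi$, with
\[
\Xi(y)=\frac i2\sum_m(-1)^{pm}h(\re x)\,G(x)^\varepsilon\big(e^{-i\pi m/\tau}+(-1)^pe^{-i\pi x/\tau}\big)B.
\]
Both $\Psi$ and $\Xi$ are sums of a fixed number of expressions
\begin{equation}\label{elementary}
\sum_m(-1)^{pm}\,a(y-m)\,e^{i\pi bm/\tau}\,\til\psi(m-d),
\end{equation}
with integers $|b|\leq2$ and $d\in\{0,1\}$. The function $a(x)$ makes sense for every real $\tau>0$, is continuous in $(\tau,\xi,x)$, is supported in $\xi\leq\re x\leq\xi+1+\eta$, and satisfies
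\begin{equation}\label{a bound}
|a(x)|\leq C(\tau+\tau^{-1})^3\,e^{\pi|\im x|/\tau}\,|G(x)|^\varepsilon.
\end{equation}

\textbf{Step 2.} (An integral formula.) Choose numbers $\xi_i$ and apply Step 1 to $(\varepsilon_i,p_i,\xi_i)$ for each $i$. Regard the resulting $\Psi_i$, $\Xi_i$, $\omega_i$ as functions of $y\in\C^n$, by evaluating them at $\ell_i(y)+\tau p_i$. Since $\ell_i$ has even coefficients, $\omega_i=e^{i\pi\ell_i(y)/\tau}$ is a monomial in the $v_j$. So $\omega_i-1=\sum_j b_{ij}(v)(v_j-1)$ for Laurent polynomials $b_{ij}$ independent of $\tau$. Put
\[
\Omega_i=\Psi_i-\sum_j\theta_j\,b_{ij}(v)\,\Xi_i\;d\overline{\ell_i(y)}.
\]
To obtain convergence, fix a large integer $P$ and put
\[
R_j=v_j^{P}\phi(\im y_j)+v_j^{-P}\big(1-\phi(\im y_j)\big)-\theta_j\,\frac{v_j^P-v_j^{-P}}{v_j-1}\;\bar\partial\big(\phi(\im y_j)\big).
\]
The elements $\Omega_i$ and $R_j$ are even and are killed by $\bar\partial+\iota$. So is
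\[
\Omega=e^{i\pi\mu(y)}\prod_i\Omega_i\prod_jR_j.
\]
Its $\theta$-free part, evaluated at $y=\tau c$, is the summand of (\ref{descendant}). As the $\ell_i$ span, $\re y$ is bounded on its support. Step 4 shows that the decay hypotheses of Lemma \ref{lem: residue} hold for large $P$. Thus $T(\tau)=\pm\tau^{-n}\int\Omega_{\mathrm{top}}\wedge dy$.

\textbf{Step 3.} (Extracting descendants.) Expand $\Omega_{\mathrm{top}}$ into a fixed finite number of terms. Each is a product of $e^{i\pi\mu(y)}$, a monomial $v^\nu$, cutoff functions of $\im y$, and one expression (\ref{elementary}) for each $i$, with summation index $m_i$ and integers $b_i,d_i$. Choose $y^*\in\R^n$ and substitute
\[
y=c+y',\qquad c\in\Z^n,\quad \re y'\in y^*+[0,1)^n,\qquad m_i=\ell_i(c)+m'_i.
\]
Because $\mu$ and the $\ell_i$ are even, $e^{i\pi\mu(y)}$ and $(-1)^{p_im_i}$ do not depend on $c$. Neither does the argument
\[
x_i=\ell_i(y')+\tau p_i-m'_i
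\]
of $a_i$. The remaining dependence on $c$ is through
\[
e^{i\pi\mu'(c)/\tau}\prod_i\psi^{\varepsilon_i}_{1/\tau}(\ell_i(c)+m'_i-d_i),\qquad \mu'(c)=2\nu\cdot c+\sum_ib_i\ell_i(c).
\]
Its sum over $c$ is the descendant $T_{m'-d,\mu'}(1/\tau)$. The coefficient of this descendant is an integral over $y'$ which makes sense for all real $\tau>0$. By the support condition on $a_i$, it vanishes unless
\begin{equation}\label{m' range}
m'_i=\ell_i(y^*)+\tau p_i-\xi_i+O(1).
\end{equation}

\textbf{Step 4.} (Choices and estimates.) Write $t=\im y$ and $|t|=\sum_j|t_j|$. By (\ref{a bound}), the integrand of each coefficient is at most a constant times
\begin{equation}\label{integrand}
(\tau+\tau^{-1})^{3f+n}\,\exp\Big(\frac{C'|t|+2\pi P(2n-|t|)}{\tau}\Big)\,e^{-\pi\mu(t)}\prod_i|G(x_i)|^{\varepsilon_i},
\end{equation}
where $C'$ does not depend on $P$, and $\im x_i=\ell_i(t)$. After enlarging $C'$, and for fixed $\tau$, the same bound holds for every term of $\Omega$ and of $\bar\partial\Omega=-\iota\Omega$.

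For (a), take $y^*=0$ and $\xi_i=-2\eta$. For $\tau\leq\tau_1$, condition (\ref{m' range}) confines $m'$ to a fixed finite set. By Lemma \ref{lem: G} (iii), the product of the last two factors of (\ref{integrand}) is at most $e^{C''(1+|t|)/\tau}$. Choose $P$ with $2\pi P\geq C'+C''+1$. Then the integrals converge, are continuous in $\tau$ by dominated convergence, and are $O(e^{C/\tau})$.

For (b), we have $\eta=\frac14$. Take $y^*=\tau c^*$ and $\xi_i=-\delta_i(\tau-\frac34)-\frac12$, which lies in the allowed range. Since $\ell_i(y^*)+\tau p_i=-\delta_i\tau$, condition (\ref{m' range}) again confines $m'$ to a finite set independent of $\tau$. Also $|\re x_i+\delta_i\tau|\leq2$ on the support of $a_i$. Apply Lemma \ref{lem: G} (iii) to the first $f-k$ factors and (iv) to the last $k$. For large $\tau$, the product of the last two factors of (\ref{integrand}) is at most
\[
\exp\big(\pi E(t)+C''|t|/\tau+C_0(f-k)(\tau+\tau^{-1})-\kappa k\tau\big).
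\]
On a bounded range of $\tau$ we use the bound from (a) instead. Since $E\leq0$, a single large $P$ gives a decay factor $e^{-|t|/\tau}$ for all $\tau\geq1$. Integration costs a power of $\tau$, and all powers of $\tau$ are absorbed by $e^{\tau}$.
\end{proof}

\subsection{Finiteness of the depth}

\begin{defn}
A factorial sum $T$ has \emph{depth at least} $\rho$ if it satisfies an identity (\ref{transformation}) on $[1,\infty)$ with $w_\alpha=O(e^{-\rho\tau})$. The $T_\alpha$ may be descendants of arbitrary data.
\end{defn}

\begin{prop}\label{prop: depth}
A factorial sum which has depth at least $\rho$ for every $\rho$ vanishes identically.
\end{prop}

The data in the definition are allowed to depend on $\rho$. The main point of the proof is to return to a fixed set of data.

\begin{proof}
Let $\DD$ be a finite set of data from which $T$ is built, and let $V$ be the union of their lists from Lemma \ref{lem: finite}. By Proposition \ref{prop: transformation} (a), there are descendants $U_1,\ldots,U_l$ and a constant $C_1$ such that
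\begin{equation}\label{inverse}
V_j(x)=\sum_{i=1}^l O(e^{C_1/x})\,U_i(1/x),\qquad x\in(0,1]\cap\Qo.
\end{equation}
Fix $\rho>C_1$ and an identity (\ref{transformation}) with $w_\alpha=O(e^{-\rho\tau})$. Let $\DD'\supset\DD$ be a finite set containing the data of its $T_\alpha$, with list $V'\supset V$.

\textbf{Step 1.} (A local basis.) Call a list of functions on $\Qo$ \emph{free} on an open interval if on no open subinterval does it satisfy a nontrivial linear relation with continuous coefficients. We claim that there are an open interval $I$ and members $B_1,\ldots,B_e$ of $V$ and $B_{e+1},\ldots,B_{e'}$ of $V'$ such that, on $I$:
\begin{itemize}
\item the list $B_1,\ldots,B_{e'}$ is free;
\item each member of $V$ is a combination of $B_1,\ldots,B_e$, and each member of $V'$ is a combination of $B_1,\ldots,B_{e'}$, with continuous coefficients.
\end{itemize}
Start with the empty list and examine the members of $V$, then those of $V'$, one at a time. If appending the next function leaves the list free, append it. Otherwise there is a relation on a subinterval in which its coefficient is not identically zero. Shrink $I$ so that this coefficient vanishes nowhere, and solve. This proves the claim.

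\textbf{Step 2.} (Moving the basis to $0$.) Choose a reduced fraction $t_0\in I$ whose numerator or denominator is even. Translate it by an even integer into $(-1,1)$, take the absolute value, and invert unless the result is $0$. The parity condition is preserved and the denominator drops, so repeating this procedure leads to $0$. Let $\gamma$ be the inverse of the composite M\"obius transformation. Then $\gamma(0)=t_0$ and $\gamma$ preserves $\Qo$.

Inversion was applied only at positive numbers. Hence, by (\ref{symmetries}) and Proposition \ref{prop: transformation} (a), each descendant evaluated at $x$ is a combination of descendants of the same datum evaluated at $\gamma x$, and conversely, with coefficients continuous near $x=0$.

Call a function \emph{tame} if it is continuous on some $(0,x_0)$ and is $O(x^{-C})$ for some $C$. Combining the above with Lemma \ref{lem: finite} and Step 1, we get, for small positive $x\in\Qo$ and with tame coefficients:
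\begin{enumerate}[(i)]
\item each $T_\alpha(x)$ is a combination of $B_1(\gamma x),\ldots,B_{e'}(\gamma x)$;
\item each $V_j(x)$ is a combination of $B_1(\gamma x),\ldots,B_e(\gamma x)$;
\item each of $B_1(\gamma x),\ldots,B_e(\gamma x)$ is a combination of the $V_j(x)$.
\end{enumerate}

\textbf{Step 3.} By (i), we have
\[
T(1/x)=\sum_{i=1}^{e'}u_i(x)B_i(\gamma x),\qquad u_i=O(x^{-C}e^{-\rho/x}),
\]
with $u_i$ continuous on some $(0,x_0)$. On the other hand, take a compact interval in $(0,x_0)$. By Proposition \ref{prop: transformation} (a) and Lemma \ref{lem: finite}, outside finitely many of its points $T(1/x)$ is a combination of the $V_j(x)$ with continuous coefficients. By (ii), it is then such a combination of $B_1(\gamma x),\ldots,B_e(\gamma x)$. Freeness and continuity give $u_i=0$ for $i>e$.

Now apply (iii) and (\ref{inverse}). For all large $\tau\in\Qo$ we obtain
\[
|T(\tau)|\leq C\tau^{C}e^{(C_1-\rho)\tau}\sum_{i=1}^l|U_i(\tau)|.
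\]
The functions $T$ and $U_i$ have period $2$. Replacing any given $\tau$ by $\tau+2m$ and letting $m\to\infty$, we get $T(\tau)=0$.
\end{proof}

\section{State sums on angled triangulations}\label{sec: state sums}
In this section we apply the results of Section \ref{sec: sums} to Turaev-Viro state sums. For a knot $K$ we write $K_b$ for $K$ colored by the $b$-th Jones-Wenzl projector, $0\leq b\leq r-2$, with any framing. We abbreviate $\{n\}_\tau$ and $\psi^\pm_\tau$ to $\{n\}$ and $\psi^\pm$, and put $[n]=\{n\}/\{1\}$.

\begin{defn}
An \emph{angled triangulation} of a pair $(N,K)$, with $N$ closed and $K$ a knot, is a one-vertex triangulation of $N$ having $K$ as an edge, together with angles in $[0,\pi]$ on the edges of each tetrahedron, such that:
\begin{itemize}
\item opposite edges of a tetrahedron have equal angles, and the three angles $\vartheta_1,\vartheta_2,\vartheta_3$ of each tetrahedron sum to $\pi$;
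\item the total angle is $0$ around $K$ and $2\pi$ around every other edge.
\end{itemize}
\end{defn}

\begin{prop}\label{prop: obstruction}
Suppose that $(N,K)$ has an angled triangulation, and that $Z_r(N,K_b)=0$ for all odd $r$ and all $1\leq b\leq r-2$. Then $Z_r(N)=0$ for all odd $r$.
\end{prop}

The rest of the section is the proof.

\subsection{The state sum}
Assign integers $a_e$ to the edges, with even sum around each face, and an integer $z$ to each tetrahedron. A face with colors $a,b,c$ has weight
\begin{equation}\label{face}
(-1)^{\frac{a+b+c}2}\,\psi^+\big(\tfrac{a+b-c}2\big)\,\psi^+\big(\tfrac{b+c-a}2\big)\,\psi^+\big(\tfrac{c+a-b}2\big)\,\psi^-\big(\tfrac{a+b+c}2+1\big).
\end{equation}
A tetrahedron has weight
\begin{equation}\label{tet}
(-1)^z\,\psi^+(z+1)\prod_{i=1}^4\psi^-(z-\sfT_i)\prod_{j=1}^3\psi^-(\sfQ_j-z).
\end{equation}
Here the $\sfT_i$ are the half-sums of the colors on its four faces, and $\sfQ_j$ is the half-sum of the four colors outside its $j$-th pair of opposite edges. An edge $e\neq K$ has weight $(-1)^{a_e}\{a_e+1\}$, and $K$ has weight $1$. Let $\Phi_\tau(a)$ be the sum of the products of all weights, over all assignments with $a_K=a$.

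The cutoffs in $\psi^\pm$ impose exactly the admissibility of the coloring and the range of summation in Racah's formula for the $6j$-symbol. So, up to a power of $\{1\}$ independent of the colors, $\Phi_\tau(a)$ is the Turaev-Viro sum with the color of $K$ fixed and its weight omitted. It vanishes unless $0\leq a\leq r-2$.

\begin{lem}\label{lem: eigen}
Under the hypothesis of Proposition \ref{prop: obstruction}, for all $\tau=s/r\in\Qo$ and $0\leq a\leq r-2$,
\begin{equation}\label{eigen}
\Phi_\tau(a)=(-1)^a[a+1]\,\Phi_\tau(0).
\end{equation}
Moreover, $\Phi_{1/r}(0)$ is a nonzero multiple of $|Z_r(N)|^2$.
\end{lem}

\begin{proof}
Let $\tau=1/r$ and $\mathsf{H}(a,b)=(-1)^{a+b}[(a+1)(b+1)]$. We use the relative Turaev-Viro formula \cite[Theorem 1.2]{Yan23}, see also \cite{BGM07}. It says that the state sum of an ideally triangulated manifold, with edge weights $\mathsf{H}(a_e,b_e)$, is a nonzero constant times the invariant $Z_r$ of its double, with the doubled edges colored by the $b_e$. Apply it to $N$ minus a ball around the vertex, with $b_K=b$ and all other $b_e=0$. Up to nonzero factors,
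\[
\sum_a\mathsf{H}(a,b)\,\Phi_\tau(a)\;\doteq\; Z_r\big(N\#\overline N,(K\#\overline K)_b\big)\;\doteq\;|Z_r(N,K_b)|^2.
\]
The second equality holds because the sphere with two points colored $b$ has a one-dimensional state space. The columns of the real matrix $\mathsf{H}$ form an orthogonal basis. So the hypothesis says that $\Phi_\tau$ is a multiple of the column $b=0$, and both claims follow for $\tau=1/r$.

After removing a common power of $\{1\}$, equation (\ref{eigen}) is a rational identity over $\Q$ between quantum integers. For every $s/r\in\Qo$ the number $e^{i\pi s/r}$ is a primitive $2r$-th root of unity, so the general case follows by Galois conjugation.
\end{proof}

\subsection{Inserting a delta function}
We use the unit Bailey pair, cf.\ \cite{Andr84}. For $j\geq 0$ with $2j+1\leq r-1$, it reads
\begin{equation}\label{Bailey}
\sum_{i=0}^j(-1)^i\{2i+1\}\,\psi^-(j-i)\,\psi^-(j+i+1)=\delta_{j,0}.
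\end{equation}
The case $j=0$ is clear. For $j\geq1$ put $u_i=(-1)^i\{i+1\}\psi^-(j-i-1)\psi^-(j+i+1)$. By the identity $\{j\}\{2i+1\}=\{i+1\}\{j-i\}+\{i\}\{j+i+1\}$, the $i$-th term of (\ref{Bailey}) is $(u_i-u_{i-1})/\{j\}$. Since $u_{-1}=u_j=0$, the sum vanishes.

Equations (\ref{eigen}) and (\ref{Bailey}) give, for \emph{every} $k\geq1$ and every $\tau\in\Qo$,
\begin{multline}\label{amplified}
\Phi_\tau(0)=\sum_{j\in\Z}\ \sum_{a\in2\Z}(-1)^{a/2}\,\Phi_\tau(a)\\
\cdot\psi^-\big(j-\tfrac a2\big)\,\psi^-\big(j+\tfrac a2+1\big)\,\psi^+(2j+1)\,\psi^+(j)^k.
\end{multline}
For $r=1$ both sides are zero. The left hand side is a factorial sum which does not depend on $k$. By Proposition \ref{prop: depth} and Lemma \ref{lem: eigen}, it remains to show that the right hand side has depth at least $\kappa k-C$, with $C$ independent of $k$.

\subsection{The estimate}
Expand each edge weight $\{a_e+1\}$ into its two exponentials, and split the summation over all variables $a_e,z,j$ into residue classes modulo $4$. This writes (\ref{amplified}) as a finite combination of descendants, with coefficients in $\C[e^{\pm i\pi\tau}]$. Each has $f$ factors, with $f-k$ independent of $k$. We check the hypotheses of Proposition \ref{prop: transformation} (b) for each of them. These hypotheses are invariant under affine changes of coordinates, so we use the original variables.

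Write $t_e$ for the coordinate of $t$ belonging to the edge $e$. The chosen exponentials give
\[
-\mu(t)=\sum_{e\neq K}\pm\, t_e,
\]
with one sign for each edge. Give $K$ the sign $+$. In each tetrahedron, call a pair of opposite edges \emph{like} if its two signs agree and \emph{unlike} otherwise, and put
\[
\delta=\sum_{\text{like}}\frac{\vartheta_l}{2\pi},\qquad\text{so that}\qquad \frac12-\delta=\sum_{\text{unlike}}\frac{\vartheta_l}{2\pi}.
\]
Define the point $c^*$ by
\[
a_e=-1\ \text{ for all }e,\qquad z=-\tfrac32-\delta\ \text{ in each tetrahedron},\qquad j=-\tfrac34.
\]
The arguments of the factorials at $c^*$ are as follows.
\begin{itemize}
\item The four arguments in (\ref{face}), and the argument $2j+1$, equal $-\frac12$. They contribute nothing to $E$.
\item The arguments $j-\frac a2$ and $j+\frac a2+1$ equal $-\frac14$ and have $\varepsilon=-1$. Their contribution to $E$ is nonpositive.
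\item The $k$ factors $\psi^+(j)$ have argument $-\frac34$, as required.
\item In (\ref{tet}) we have $z+1=-\frac12-\delta$, $z-\sfT_i=-\delta$ and $\sfQ_j-z=-\frac12+\delta$.
\end{itemize}
All these numbers lie in $[-1,0]$.

Now regard $z,\sfT_i,\sfQ_j$ as linear functions of $t$, and put $\sfQ_0=0$. The factorials of one tetrahedron contribute to $E$ the amount
\begin{equation}\label{tet weight}
-\delta\sum_{j=0}^3|\sfQ_j-z|-\big(\tfrac12-\delta\big)\sum_{i=1}^4|\sfT_i-z|.
\end{equation}
Let $t_l,t'_l$ be the coordinates on its $l$-th pair of opposite edges. Then $t_l+t'_l$ is the sum of two of the $\sfQ_j$ minus the sum of the other two. Likewise, $t_l-t'_l$ is the sum of two of the $\sfT_i$ minus the sum of the other two. By the triangle inequality, (\ref{tet weight}) is at most
\[
-\sum_{\text{like}}\frac{\vartheta_l}{2\pi}\,|t_l+t'_l|-\sum_{\text{unlike}}\frac{\vartheta_l}{2\pi}\,|t_l-t'_l|.
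\]
On the other hand, the conditions on total angles give
\[
-\mu(t)=\sum_{\text{tetrahedra}}\ \sum_{l=1}^3\frac{\vartheta_l}{2\pi}\,(\pm\, t_l\pm t'_l),
\]
with the chosen signs. Adding up, we get $E\leq0$. So Proposition \ref{prop: transformation} (b) applies, and Proposition \ref{prop: obstruction} is proved. \qed

\section{From TQFT vectors to discs}
In this section we construct the angled triangulations and use them to find discs. We need the following standard properties of $Z_r$ \cite{BHMV95}. They hold up to phases coming from the framing anomaly, which play no role.
\begin{enumerate}[(T1)]
\item A closed surface $\Sigma$ has a finite-dimensional Hilbert space $V_r(\Sigma)$, spanned by the vectors of framed links in any handlebody bounded by $\Sigma$. A manifold $X$ has a vector $Z_r(X)\in V_r(\partial X)$, and gluing corresponds to contraction. The vector of a handlebody is nonzero.
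\item For closed $N$, one has $Z_r(X\#N)=Z_r(X)Z_r(N)/Z_r(S^3)$.
\item A simple closed curve $\gamma\subset\Sigma$ acts on $V_r(\Sigma)$ by insertion, with the surface framing. If $\gamma$ is the meridian of a solid torus, the vectors $e_b$ of the colored core form an orthonormal basis, and $\gamma e_b=-2\cos(\pi(b+1)/r)\,e_b$. A longitude maps $e_0$ to a nonzero multiple of $e_1$.
\end{enumerate}
We say that $\gamma\subset\partial X$ has \emph{no flux} if, for every odd $r\geq3$,
\begin{equation}\label{no flux}
Z_r(X)\neq0\qquad\text{and}\qquad \gamma\, Z_r(X)=-2\cos(\pi/r)\,Z_r(X).
\end{equation}
The equation holds whenever $\gamma$ bounds a disc in $X$. If $\partial X$ is a torus and $\gamma$ is essential in it, then by (T3) condition (\ref{no flux}) says that $Z_r(X)$ is a nonzero multiple of the vector of the solid torus with meridian $\gamma$.

\subsection{Angled triangulations from taut ones}
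A \emph{taut ideal triangulation} has cooriented faces, with two pointing into and two out of each tetrahedron. The edge between the two inward faces and the edge between the two outward faces get the angle $\pi$, and the other four get $0$. The total angle around each edge is required to be $2\pi$. The 2-skeleton is then a branched surface. We use the following special case of Lackenby's existence theorem.

\begin{thm}[{\cite[Theorems 1 and 2]{Lac00}}]\label{thm: Lackenby}
Let $Y$ be an irreducible 3-manifold without essential annuli, whose boundary is an incompressible torus. Let $F\subset Y$ be a connected, oriented, properly embedded surface bounded by one essential curve, which minimizes the Thurston norm in its class. Then $Y$ has a taut ideal triangulation whose 2-skeleton carries $F$.
\end{thm}

\begin{lem}\label{lem: prisms}
In this situation, suppose that $F$ has genus one. Let $N$ be the Dehn filling of $Y$ along $\partial F$, and let $K$ be the core of the filling. Then $(N,K)$ has an angled triangulation.
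\end{lem}

\begin{proof}
Since $F$ is carried by the 2-skeleton, it is a union of parallel copies of faces. This gives an ideal triangulation of $F$ with two triangles. Cut $Y$ along $F$ and insert $F\times[0,1]$. Collapse each circle $\partial F\times\{u\}$ to a point, and collapse the remaining annulus of the boundary to a single point. The result is $N$, and the image of $\partial F\times[0,1]$ is $K$. It is decomposed into the original tetrahedra and two triangular prisms. There is one vertex, and all vertical edges of the prisms are identified with $K$.

Orient the three edges of $F$ so that neither triangle is a cycle. This orders the corners of each triangle as $a<b<c$. Divide its prism into the tetrahedra
\[
[a_0b_0c_0c_1],\qquad[a_0b_0b_1c_1],\qquad[a_0a_1b_1c_1].
\]
These subdivisions agree on the vertical squares. Each new tetrahedron has exactly one vertical edge. Give that edge and its opposite the angle $0$, and give the other four edges the angle $\pi/2$. Within one prism, each horizontal edge then has total angle $\pi/2$, each diagonal has total angle $\pi$, and each vertical edge has total angle $0$. Keep the taut angles on the original tetrahedra.

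Thus $K$ has total angle $0$ and each diagonal has total angle $2\pi$. Each edge of $F\times\{0\}$ or $F\times\{1\}$ receives $\pi$ from the prisms. Finally, consider an original edge through which $w$ sheets of $F$ pass. Every sheet separates the two angles $\pi$ at this edge from each other, and the edge is split into $w+1$ edges. Each of them receives $\pi$ from above and $\pi$ from below, either from a tetrahedron or from $F\times[0,1]$. All other angles at it are $0$.
\end{proof}

\subsection{Curves with no flux}

\begin{prop}\label{prop: disc}
Let $X$ have connected boundary, and let $\gamma\subset\partial X$ be a simple closed curve with no flux. Then $\gamma$ bounds a properly embedded disc in $X$.
\end{prop}

\begin{proof}
Suppose not. By Dehn's lemma, $\gamma$ is nontrivial in $\pi_1(X)$.

\textbf{Step 1.} (Reduction to torus boundary.) Let $X_1$ be the exterior of $\gamma$ in the double $DX$, chosen invariant under the reflection. Let $\gamma_1\subset\partial X_1$ be a parallel of $\gamma$ lying in $\partial X$, and let $m$ be the meridian. Filling $X_1$ along $m$ gives $DX$, and $Z_r(DX)=\|Z_r(X)\|^2\neq0$. So $Z_r(X_1)\neq0$. The manifold $X_1$ contains a slightly shrunken copy of $X$, and $\gamma_1$ is isotopic, as a framed curve, to the copy of $\gamma$ on its boundary. By (T1), $\gamma_1$ has no flux.

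We claim that $\partial X_1$ is incompressible. A compressing slope spans the kernel of $H_1(\partial X_1;\Q)\to H_1(X_1;\Q)$, so it is preserved by the reflection. Hence it is $\gamma_1$ or $m$. It is not $\gamma_1$, because the folding map $X_1\to X$ sends $\gamma_1$ to a curve homotopic to $\gamma$. If it were $m$, then $X_1$ would be the connected sum of a closed manifold and a solid torus with longitude $\gamma_1$. By (T2) and (T3), the nonzero vector $Z_r(X_1)$ would not be an eigenvector of $\gamma_1$. This proves the claim.

Write $X_1=X_2\#N_1$ with $N_1$ closed and $X_2$ irreducible. The torus $\partial X_2$ is incompressible. By (T2), $Z_r(N_1)\neq0$ for all odd $r$, so $\gamma_1$ has no flux in $X_2$.

\textbf{Step 2.} (Removing annuli.) Let $X_W$ be the exterior of the Whitehead link $U_1\cup U_2$. Glue $X_2$ to $X_W$ along the torus of $U_1$, matching $\gamma_1$ with the meridian of $U_1$, and call the result $Y$. Both pieces are irreducible with incompressible boundary, so the same holds for $Y$. An essential annulus in $Y$, after minimizing its intersection with the gluing torus, would give an essential annulus in $X_W$. There is none, since $X_W$ is hyperbolic.

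The longitude $\lambda$ of $U_2$ bounds a disc meeting $U_1$ in two points of opposite sign. Tubing along $U_1$ gives a genus one surface $F\subset X_W$ with $\partial F=\lambda$. It minimizes the Thurston norm in $Y$. Indeed, a representative of norm zero would have an odd number of essential boundary curves, and would thus give a compression of $\partial Y$. By Theorem \ref{thm: Lackenby} and Lemma \ref{lem: prisms}, the filling $(N,K)$ of $Y$ along $\lambda$ has an angled triangulation.

\textbf{Step 3.} Up to a nonzero factor, $Z_r(Y)$ does not change if $X_2$ is replaced by the solid torus with meridian $\gamma_1$. This replacement turns $Y$ into the exterior of the unknot $U_2$, which is a solid torus with meridian $\lambda$. By (T3), for every odd $r$ we have $Z_r(N,K_b)=0$ for $b\neq0$ and $Z_r(N)\neq0$. This contradicts Proposition \ref{prop: obstruction}.
\end{proof}

\section{The classification}

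\subsection{Proof of Theorem \ref{thm 1}}\label{ss: proof 1}
(a) Let $X$ and $X'$ be the closures of the complements of $j(H_g)$ and $j'(H_g)$. Both boundaries are identified with $\Sigma=\partial H_g$. The number $W_j(r,L)$ is the contraction of $Z_r(X)$ with the vector of $(H_g,L)$, and similarly for $j'$. By (T1), proportionality gives
\[
Z_r(X')=c_rZ_r(X),\qquad c_r\neq0.
\]
Let $\gamma_1,\ldots,\gamma_g\subset\Sigma$ bound a complete system of meridian discs of the handlebody $X$. They have no flux in $X$, hence no flux in $X'$. By Proposition \ref{prop: disc}, they bound discs in $X'$. The $\gamma_i$ are disjoint, so the discs can be made disjoint by surgery along innermost circles of intersection.

A regular neighborhood of the union of $j'(H_g)$ with these discs is $H_g$ with 2-handles attached along the $\gamma_i$. This is $M$ with an open ball removed, compatibly with orientations and with the embeddings of $H_g$. The rest of $M'$ is bounded by a sphere. Capping it off gives $N$ with $M'\cong M\#N$.

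(b) If $\WW(M)\subset\WW(M')$, apply (a) to a Heegaard embedding into $M$. By (T2), $c_r=Z_r(N)/Z_r(S^3)$ up to a phase, so $Z_r(N)\neq0$. Conversely, any embedding into $M$ can be isotoped off the ball used for the connected sum. By (T2), its functionals in $M$ and in $M\#N$ are proportional.

(c) If $\WW(M)=\WW(M')$, then (b) gives $M'\cong M\#N$ and $M\cong M'\#N'$. Hence $M\cong M\#N\#N'$. By uniqueness of the prime decomposition \cite{Mil62}, $N\cong S^3$. The converse is clear. \qed

\subsection{Proof of Theorem \ref{thm 2}}\label{ss: proof 2}
Let $\Hab=\varprojlim\Z[q]/((1-q)\cdots(1-q^n))$ be the Habiro ring. We use two known results.
\begin{itemize}
\item For a framed link $L$ in an integral homology sphere $M$, there are an integer $d$ and an element $\varphi_M(L)\in q^{d/4}\,\Hab$ whose value at $q^{1/4}=e^{i\pi/2r}$ is $Z_r(M,L)/Z_r(S^3)$. See \cite[Sections 2.3 and 3.1]{GL23}, which extends \cite{Hab08}.
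\item The Taylor expansion at any root of unity is injective on $\Hab$ \cite{Hab04}.
\end{itemize}
The series $Z^{\mathrm{pert}}(M,L)$ is the Taylor expansion of $\varphi_M(L)$ at $q^{1/4}=1$.

We first check that this series determines $\varphi_M(L)$, including the fractional power. Suppose that $q^{d/4}u=u'$ in $\Q[[q-1]]$, with $u,u'\in\Hab$ nonzero. Then $q^du^4=u'^4$ in $\Hab$. Let $a,a'$ be the leading coefficients of the expansions of $u,u'$ at $q=-1$. They are nonzero integers with $(-1)^da^4=a'^4$, so $d$ is even. Then $q^{d/2}u^2=u'^2$ in $\Hab$, so $(-1)^{d/2}a^2=a'^2$ and $4$ divides $d$. Hence $q^{d/4}u=u'$ holds in $\Hab$.

Consequently, two embeddings with the same perturbative functional have the same Wilson functional. So $\WW^{\mathrm{pert}}(M)=\WW^{\mathrm{pert}}(M')$ implies $\WW(M)=\WW(M')$, and Theorem \ref{thm 1} (c) gives $M\cong M'$. The converse is clear. \qed

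\appendix

\section{Some technical proofs}

\subsection{Proof of Lemma \ref{lem: finite}}\label{app: finite}
Let $\mathbb{T}_d$ be the algebra over $\C(v)$ generated by the shifts $L_i^{\pm1}$ of $\Z^d$ and the multiplications $M_i^{\pm1}$ by $v^{\pm n_i}$. A finitely generated $\mathbb{T}_d$-module is \emph{holonomic} if its Gelfand-Kirillov dimension is at most $d$. If $\mathcal{M}$ is holonomic, then $\mathcal{M}/(L_d-1)\mathcal{M}$ and $\mathcal{M}/(M_d-1)\mathcal{M}$ are holonomic over $\mathbb{T}_{d-1}$, see \cite{Sab93} and \cite[Section 3]{GL16}.

Put $v=e^{i\pi\tau}$ and consider the function $\Pi(c,u)=\prod_i\psi^{\varepsilon_i}_\tau(u_i)$ on $\Z^n\times\Z^f$. It is constant in $c$ and satisfies the recursion (\ref{recursion}) in each $u_i$. These equations have coefficients in $\C[v^{\pm1}]$ and do not otherwise depend on $\tau$. With $v$ an indeterminate, they define a cyclic $\mathbb{T}_{n+f}$-module $\mathcal{M}$. It is an exterior product of holonomic modules in one variable, so it is holonomic.

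Change coordinates from $(c,u)$ to $(c,u')$, where $u'=u-\ell(c)$. Divide $\mathcal{M}$ by the images of $L-1$ for the $n$ variables $c$, and by the images of $M-1$ for the $f$ variables $u'$. The quotient is finite-dimensional over $\C(v)$.

For an operator $D$ with coefficients in $\C[v^{\pm1}]$, the finite sum $\sum_c(D\Pi)|_{u'=0}$ is a function of $\tau\in\Qo$. It vanishes on all the relations just imposed, and each descendant arises from a monomial $D$. Choose finitely many of these monomials whose classes span the classes of all of them, and let $V$ be the corresponding descendants. Each linear relation in the quotient becomes an identity on $\Qo$ after multiplication by a nonzero polynomial in $v$. Such a polynomial vanishes at $e^{i\pi\tau}$ for only finitely many denominators. \qed

\subsection{Proof of Lemma \ref{lem: G}}\label{app: G}
The double sine function is defined for $0<\re z<1+\tau$ by
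\[
\log S_\tau(z)=\int_0^\infty\left(\frac{\sinh((1+\tau-2z)u)}{2\sinh u\,\sinh\tau u}-\frac{1+\tau-2z}{2\tau u}\right)\frac{du}u.
\]
It extends meromorphically and satisfies the standard identities (see e.g.\ \cite{Rui97})
\begin{gather*}
S_\tau(z+\tau)=2\sin(\pi z)S_\tau(z),\qquad S_\tau(z+1)=2\sin(\pi z/\tau)S_\tau(z),\\
S_\tau(z)=S_{1/\tau}(z/\tau),\qquad S_\tau(\tau)=\sqrt\tau.
\end{gather*}
Put $G(x)=S_\tau(x+\tau)/\sqrt\tau$. Then (i) is immediate.

For irrational $\tau$ and $n,m\geq0$, the functional equations give
\[
G(n\tau-m)=(-1)^{nm}\,\frac{\{1\}_\tau\cdots\{n\}_\tau}{\{1\}_{1/\tau}\cdots\{m\}_{1/\tau}}.
\]
Now let $\tau=s/r$ and $-\tau<n\tau-m<1$. Then $n\geq0$ if and only if $m\geq0$, and $n\leq r-1$ if and only if $m\leq s-1$. Outside these ranges both sides of (\ref{reciprocity}) vanish. Inside them, (\ref{reciprocity}) follows from the displayed formula by continuity in $\tau$. This proves (ii).

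For $z=\frac{1+\tau}2-a+it$ with $a,t$ real, taking real parts gives
\begin{equation}\label{real part}
\log|S_\tau(z)|=\int_0^\infty\left(\frac{\sinh(2au)\cos(2tu)}{2u\sinh u\,\sinh\tau u}-\frac a{\tau u^2}\right)du.
\end{equation}
Let $g(u)$ be the integrand at $t=0$. Since $\int_0^\infty(1-\cos2tu)\,u^{-2}du=\pi|t|$, we have
\[
\Big|\log|S_\tau(z)|+\frac{\pi a|t|}\tau\Big|\leq\int_0^\infty|g(u)|\,du.
\]
For $\tau\geq1$, the range of $x$ in (iii) is $|2a|\leq\tau+\frac12$. In this range $|g(u)|\leq C\tau^2$ for $u\leq1/\tau$, by Taylor expansion, and $|g(u)|\leq C/u^2$ for $u\geq1/\tau$. So the last integral is $O(\tau)$. Since $a=\frac{1-\tau}2-\re x$, this proves (iii) for $\tau\geq1$. The case $\tau\leq1$ follows from $S_\tau(z)=S_{1/\tau}(z/\tau)$.

In (iv), we have $\alpha:=a/\tau\in[\frac15,\frac13]$ for large $\tau$. Using $\cos\leq1$ and $\sinh u\geq u$ in (\ref{real part}), we get
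\[
\log|G(x)|\leq\log|S_\tau(z)|\leq\tau\int_0^\infty\left(\frac{\sinh2\alpha w}{2\sinh w}-\alpha\right)\frac{dw}{w^2}.
\]
The integrand is negative because $0<2\alpha<1$, and the integral is continuous in $\alpha$. This proves (iv). \qed

\subsection{Proof of Lemma \ref{lem: residue}}\label{app: residue}
We use induction on $n$, the case $n=0$ being trivial. Write $\Omega=\Omega'+\theta_n\Omega''$, with $\Omega'$ and $\Omega''$ free of $\theta_n$. Let $\Omega'_{\mathrm{top}}$ be the coefficient of $\theta_1\cdots\theta_{n-1}$ in $\Omega'$. The coefficient of the same monomial in $(\bar\partial+\iota)\Omega=0$ gives
\[
(v_n-1)\,\Omega_{\mathrm{top}}=\pm\,\bar\partial\Omega'_{\mathrm{top}}.
\]
The function $1/(v_n-1)$ has simple poles at $y_n\in\tau\Z$, with residue $\tau/2\pi i$, and is bounded away from them. By Stokes' theorem and the decay hypotheses,
\[
\int_{\C^n}\Omega_{\mathrm{top}}\wedge dy_1\wedge\cdots\wedge dy_n=\pm\,\tau\sum_{y_n\in\tau\Z}\int_{\C^{n-1}}\Omega'_{\mathrm{top}}\wedge dy_1\wedge\cdots\wedge dy_{n-1}.
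\]
The sum is finite. On each of these hyperplanes $v_n=1$, so the restriction of $\Omega'$ satisfies the hypotheses of the lemma in $n-1$ variables. \qed

\end{document}
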